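\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\hW}{\widehat W}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Kinetic Limit for the Vortex Model]{Kinetic Limit for the 2D Vortex Model with General Circulations and Anisotropic Viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q35, 82C40, 60K35}
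\keywords{Point Vortices, Propagation of Chaos, Lenard--Balescu Equation, Relative Entropy}

\begin{document}

\begin{abstract}
We derive a nonlinear kinetic equation from a system of $N$ stochastic point vortices on the collisional time scale $t\sim N$, where the mean-field approximation breaks down. The vortices have circulations of arbitrary signs and interact through the exact Biot--Savart law. Their viscosity is of order one along the streamlines of a stable shear flow and of order $1/N$ across them. We prove quantitative propagation of chaos towards an equation of Lenard--Balescu type, with all collective effects, for as long as its solution is regular and linearly stable. Near Couette flow we then let the viscosities vanish and obtain the collisional diffusion equation of Dubin and Chavanis, with its Coulomb logarithm and an explicit constant. The proof rests on a relative entropy corrected by the solution of an operator Riccati equation.
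\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\T=\R/2\pi\mathbb Z$. We study $N$ point vortices on the cylinder $\T\times\R$, with positions $(X_i,Y_i)$ and circulations $2\pi m_i/N$, which move according to
\begin{equation}\label{sde}
\begin{aligned}
dX_i&=(sY_i+u_i^1)\,dt+\sqrt{2\sigma}\,dB_i^1,\\
dY_i&=u_i^2\,dt+\sqrt{2\kappa/N}\,dB_i^2,
\end{aligned}
\qquad u_i=\frac1N\sum_{j\ne i}m_jK(X_i-X_j,Y_i-Y_j).
\end{equation}
The Brownian motions are independent, $\sigma,\kappa>0$, and $s\in\R$ is the strength of a background Couette flow, possibly zero. The $m_i$ are independent with a compactly supported law $\lambda$ and may have either sign. The Biot--Savart kernel of the cylinder is
\[
K(x,y)=\frac{(-\sinh y,\ \sin x)}{2(\cosh y-\cos x)}=\sum_{k\in\mathbb Z}K_k(y)e^{ikx},
\]
where $K_0=(-\frac12\operatorname{sgn}y,0)$ and, for $k\neq0$,
\[
K_k=(G_k',-ikG_k),\qquad G_k(y)=\frac{e^{-|k||y|}}{2|k|}.
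\]

For times of order one, large vortex systems follow the mean-field vorticity equation. Feng--Wang \cite{FW} made this quantitative for general circulations and isotropic viscosity on the plane. When there is almost no viscosity across the streamlines, however, every shear flow is stationary for the mean-field equation, which says nothing about the later evolution. Physicists predict that the discreteness of the vortices then drives a slow relaxation, over times of order $N$ up to a logarithm \cite{DO,Ch1,DJin,Du,Ch2}. This is the mechanism expected to carry a vortex gas towards the equilibria of Onsager \cite{On}. The purpose of this article is to prove such a kinetic description for \eqref{sde}.

\subsection{Liouville Equation and Kinetic Equation}

Write $w=(m,y)$ and $z=(x,w)$, with reference measures $dw=\lambda(dm)dy$ and $dz=dx\,dw$, where $dx$ is the normalized measure on $\T$. The joint density $F^N$ solves
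\begin{equation}\label{liouville}
\partial_tF^N+\mathcal AF^N=\sigma\Delta_xF^N+\frac\kappa N\Delta_yF^N,\qquad
\mathcal A=\sum_i\big(sy_i\partial_{x_i}+u_i\cdot\nabla_i\big).
\end{equation}
If $K$ is truncated to the modes $|k|\le M$, it becomes bounded and remains divergence free, and \eqref{liouville} is classically well posed. By a solution we mean any weak limit of these solutions as $M\to\infty$. All our estimates are uniform in $M\ge N^{20}$. We denote the $n$-particle marginal by $F^{N,n}$.

To a probability density $g(w)$ we associate
\[
\omega=\int mg\,d\lambda,\qquad E=\int m^2g\,d\lambda,\qquad U=sy-\tfrac12\operatorname{sgn}*\,\omega .
\]
The mean flow is $(U(y),0)$, and $U'=s-\omega$. For $k\ge1$ and $\im c>0$, let $G_k^c(y,y')$ be the Green function, when it exists, of the Rayleigh operator
\begin{equation}\label{rayleigh}
k^2-\partial_y^2-\frac{\omega'(y)}{U(y)-c}.
\end{equation}
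With the Poisson kernel $P_\varepsilon(r)=\varepsilon/(\pi(r^2+\varepsilon^2))$, define
\begin{equation}\label{kernel}
\cK(y,y')=2\pi\sum_{k\ge1}k\int_\R|G_k^{r+i\sigma k}(y,y')|^2\,P_{\sigma k}(U(y)-r)\,P_{\sigma k}(U(y')-r)\,dr
\end{equation}
and $\cK f=\int\cK(\cdot,y')f(y')dy'$. In the slow time $\tau=t/N$, the kinetic equation is
\begin{equation}\label{LB}
\partial_\tau g=\kappa\partial_y^2g+\partial_y\Big((\cK E)\,\partial_yg-m\,g\,\cK\omega'\Big).
\end{equation}
This is the Lenard--Balescu equation for vortices in a unidirectional flow \cite{Ch2}, with the resonance $U(y)=U(y')$ broadened by the viscosity. Its collision term dissipates $\int g\log g$ at the rate
\[
\frac12\iint\cK(y,y')\big(m'\partial_y\log g(w)-m\,\partial_{y'}\log g(w')\big)^2g(w)g(w')\,dw\,dw'.
\]

\begin{defi}[Regular and Stable Solutions]
A datum $g_0>0$ on $\operatorname{supp}\lambda\times\R$ is \emph{regular} if it is continuous, $\int g_0\,dy=1$ for each $m$, $\int|y|g_0\,dw<\infty$, and all $\partial_y^n\log g_0$ with $n\ge1$ are bounded and continuous. A solution on $[0,T]$ is \emph{regular} if this holds uniformly in $\tau$ and all $\partial_\tau\partial_y^n\log g$ with $n\ge0$ are bounded and continuous. It is \emph{stable} if, at every time, \eqref{rayleigh} is injective on $H^1(\R)$ whenever $k\ge1$ and $\im c\ge\sigma k$.
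\end{defi}

Stability holds for every $\sigma>0$ if the inviscid flow has no growing mode. It also holds for an arbitrary profile once $\sigma>\|\omega'\|_\infty$.

\subsection{Main Results}

Throughout, $F^N(0)=g_0^{\otimes N}$. Thus the vortices are initially independent and uniformly distributed in $x$.

\begin{thm}[Propagation of Chaos on the Kinetic Time Scale]\label{main}
Let $\sigma,\kappa,T>0$ and $s\in\R$, and let $g$ be a regular stable solution of \eqref{LB} on $[0,T]$. There is a constant $C$ such that, for all $N\ge2$ and $1\le n\le N$,
\[
\sup_{0\le\tau\le T}\big\|F^{N,n}(N\tau)-g(\tau)^{\otimes n}\big\|_{L^1}\le C\sqrt n\,\frac{(\log N)^C}{N^{1/4}}.
\]
\end{thm}

There is no smallness condition on the circulations, the data or $T$. The mean-field equation would predict $\partial_\tau g=\kappa\partial_y^2g$. So, unless the collision term vanishes on $g_0$, the mean-field approximation is valid for $t=o(N)$ and fails at times of order $N$.

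\begin{prop}[Existence]\label{exist}
Every regular stable datum generates a regular stable solution of \eqref{LB} on some interval $[0,T]$ with $T>0$.
\end{prop}

Next we let the viscosities vanish. Take $s=1$ and set
\[
\Lambda=\frac\pi4\log\frac1\sigma,\qquad \kappa=\nu\Lambda,\qquad \theta=\Lambda\tau .
\]
The limit equation is local:
\begin{equation}\label{dubin}
\partial_\theta\bar g=\nu\partial_y^2\bar g+\partial_y\left(\frac{\bar E\,\partial_y\bar g-m\,\bar g\,\partial_y\bar\omega}{1-\bar\omega}\right).
\end{equation}
Here $\bar\omega$ and $\bar E$ are the moments of $\bar g$, and $1-\bar\omega$ is the self-consistent shear. For $\nu=0$ this is the multi-species collisional equation of Dubin \cite{Du} in planar geometry, with the diffusion and drift found by Chavanis \cite{Ch1}. We write $C^r$ for the H\"older spaces in $y$.

\begin{thm}[Vanishing Viscosity]\label{inviscid}
There is an absolute constant $\varepsilon_0>0$ such that the following holds for every regular $g_0$ with $\|\omega_0\|_{C^{3/2}}\le\varepsilon_0$.
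\begin{enumerate}
\item For each $\nu>0$, equation \eqref{dubin} has a global regular solution $\bar g^\nu$ with datum $g_0$. Given $T>0$, for all small $\sigma$ equation \eqref{LB} has a regular stable solution $g^\sigma$ on $[0,T/\Lambda]$ with the same datum, and
\[
\sup_{\theta\le T}\sup_m\|g^\sigma(\theta/\Lambda)-\bar g^\nu(\theta)\|_{C^{3/2}}\le\frac{C}{\Lambda},
\]
where $C$ is independent of $\sigma$.
\item If $\lambda$ has finite support, there is $T_0>0$ such that, as $\nu\to0$, $\bar g^\nu$ converges in $C([0,T_0];L^1)$ to a classical solution $\bar g^0$ of \eqref{dubin} with $\nu=0$.
\end{enumerate}
\end{thm}

Only the signed vorticity has to be small. The moment $E$, and with it the collision term, may be large. The two theorems and a diagonal argument give the following.

\begin{cor}[Derivation of the Collisional Diffusion Equation]
In the setting of Theorem \ref{inviscid}, let either $\nu>0$ and $T>0$, or $\nu=0$ and $T=T_0$ as in {\rm(2)}. There are sequences $\sigma_N\to0$ and $\nu_N\to\nu$ such that the system \eqref{sde} with $\kappa=\nu_N\Lambda_N$ satisfies, for every $n$,
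\[
\lim_{N\to\infty}\ \sup_{\theta\le T}\big\|F^{N,n}(N\theta/\Lambda_N)-\bar g^\nu(\theta)^{\otimes n}\big\|_{L^1}=0 .
\]
\end{cor}

Multiplying \eqref{dubin} by $m$ and integrating gives $\partial_\theta\bar\omega=\nu\partial_y^2\bar\omega$. At this order, collisions redistribute the species and leave the vorticity unchanged. For identical vortices the collision term of \eqref{dubin} vanishes, so general circulations are essential to this limit.

\subsection{Discussion on the Model}

The horizontal noise preserves every $y_i$, so it causes no transport across the streamlines by itself. The whole collision term comes from the Biot--Savart interaction. The role of this noise is to erase the correlations left by past encounters. The vertical noise is used to solve the kinetic equation, and the estimates of Section \ref{sec2} require no lower bound on $\kappa$.

The deterministic problem remains open, as does the case of an isotropic viscosity of order $1/N$. In the corollary $\sigma_N$ vanishes slowly, at a rate that we do not quantify. Accordingly, the Coulomb logarithm is cut off at the viscous length $\sqrt\sigma$, whereas the noiseless theory cuts it off at the distance between vortices.

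\subsection{Related Works}

Propagation of chaos for viscous vortices goes back to Osada \cite{Os} and Fournier--Hauray--Mischler \cite{FHM}. Entropic rates were obtained by Jabin--Wang \cite{JW}, made uniform in time by Guillin--Le Bris--Monmarch\'e \cite{GLM}, and extended to general circulations on the plane in \cite{FW}. Wang--Zhao--Zhu \cite{WZZ} identified the Gaussian fluctuations. In these works the viscosity is isotropic and of order one, and the fluctuations never change the leading-order evolution.

The kinetic theory of vortices was developed formally by Dubin--O'Neil \cite{DO}, Chavanis \cite{Ch1,Ch2}, Dubin--Jin \cite{DJin} and Dubin \cite{Du}. For Newtonian particles with smooth forces, Duerinckx \cite{D} and Duerinckx--Saint-Raymond \cite{DSR} obtained the Lenard--Balescu operator as a correction on times much shorter than $N$. Duerinckx--Le Bihan \cite{DLB} treated a tagged particle in a truncated hierarchy. Duerinckx--Jabin \cite{DJ1} studied a tagged vortex near thermal equilibrium. We know of no earlier derivation of a nonlinear kinetic equation from a vortex system on the collisional time scale.

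Several ideas below are borrowed. Correcting the reference measure in Yau's relative entropy method \cite{Y} comes from \cite{EMY,FUY}, and a pair weight also appears in the modulated free energy of \cite{BJW}. The Gaussian structure of the likelihood ratio on mean-field times is developed in \cite{DJ2}. Adding a noise that preserves the slow variables follows \cite{OVY,LO}. Bouchet--Nardini--Tangarife \cite{BNT} use a Lyapunov equation in the same way in their formal averaging theory of jets. As in \cite{JW,FW}, we remove the singularity of $K$ by integrating by parts.

The main difficulty here is that the entropy may grow only by $o(1)$ per unit time, while the mean-field estimates lose $O(1)$. We therefore have to compute every term of order one exactly.

\subsection{Outline of the Article}

Section \ref{sec2} proves Theorem \ref{main}, assuming a proposition on the linearized flow. Section \ref{sec3} proves that proposition and Proposition \ref{exist}. Section \ref{sec4} gives estimates that are uniform in $\sigma$ and proves Theorem \ref{inviscid}.

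\section{Proof of the Kinetic Limit}\label{sec2}

In this section $N$ is large, $g$ is evaluated at $\tau=t/N$, and $a=\partial_y\log g$. The constants $C,c_0>0$ do not depend on $N$ or $\tau$. The letter $\ell$ stands for $C(\log N)^C$ and may change from line to line. We set $\Theta=N^{3/4}$.

\subsection{The Pair Corrector}

We identify a kernel $P(w,w')$ with its integral operator on $L^2(g\,dw)$. The commutator $[U,P]$ has kernel $(U(y)-U(y'))P(w,w')$. For $k\ne0$ put
\[
\gamma_k=\sigma k^2,\qquad b_k=m'K_k(y-y'),\qquad v_k=-ik\,m'G_k(y-y'),\qquad B_k=a(w)v_k .
\]
Thus $v_k$ is the second component of $b_k$, and $B_k(w,w)$ is purely imaginary.

\begin{prop}[Correlation and Corrector]\label{corrector}
There are continuous Hermitian kernels $q_k=\overline{q_{-k}}$ and $h_k=\overline{h_{-k}}$ with $c_0\le1+q_k\le C$ as operators, $1-h_k=(1+q_k)^{-1}$, and
\begin{equation}\label{qbounds}
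|q_k|+|h_k|+|\partial_\tau h_k|\le Ck^{-2},\qquad|\partial_yq_k|+|\partial_yh_k|\le C|k|^{-1}.
\end{equation}
They satisfy the Lyapunov and Riccati equations
\begin{gather}
2\gamma_kq_k+ik[U,q_k]+B_k(1+q_k)+(1+q_k)B_k^*=0,\label{lyap}\\
2\gamma_k(h_k-h_k^2)+ik[U,h_k]+(1-h_k)B_k+B_k^*(1-h_k)=0.\label{ricc}
\end{gather}
Moreover, the functions $J_k(w)=\re\,(q_kv_k^*)(w,w)$ satisfy
\begin{equation}\label{flux}
\sum_{k\ne0}J_k=m\,\cK\omega'-a\,\cK E .
\end{equation}
\end{prop}

The marginal $\int g\,d\lambda$ is bounded because $a$ is. Hence \eqref{qbounds} gives $|J_k|+|\partial_yJ_k|\le Ck^{-2}$, and \eqref{LB} implies
\begin{equation}\label{LB2}
\partial_\tau\log g-\kappa\frac{\partial_y^2g}{g}=-\sum_{0<|k|\le N^5}(\partial_y+a)J_k+O(N^{-5}).
\end{equation}

A \emph{pair kernel} is a real function
\[
\Phi(z,z')=\sum_{0<|k|\le2N^{20}}\Phi_k(w,w')e^{ik(x-x')},
\]
possibly vector valued. It may depend on $\mathbf w=(w_1,\dots,w_N)$ as a parameter. Derivatives act on the first argument. We write
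\[
\xi_i(\Phi)=\frac1N\sum_{j\ne i}\Phi(z_i,z_j),\qquad \xi=(\xi_i)_{i\le N},\qquad Q(\Phi)=\sum_i\xi_i(\Phi).
\]
Note that $Q(\Phi)$ depends only on the Hermitian parts of the $\Phi_k$. For a signed measure $\rho$, define a pair kernel $[\Phi,\Psi]_\rho$ and a function $\langle\Phi,\Psi\rangle$ by
\[
[\Phi,\Psi]_{\rho,k}(w',w'')=\int\overline{\Phi_k(w,w')}\cdot\Psi_k(w,w'')\,\rho(dw),\qquad
\langle\Phi,\Psi\rangle=\sum_k\overline{\Phi_k}\cdot\Psi_k .
\]

Let $h$ be the pair kernel with coefficients $h_k$ for $0<|k|\le N^5$, and $b$ the one with coefficients $b_k$ for $0<|k|\le N^{20}$. The corrector is
\[
W=\tfrac12Q(h),\qquad\hW=\chi(W).
\]
Here $\chi(r)=r$ for $r\le\Theta$, $\chi\le2\Theta$, $0\le\chi'\le1$ and $|\chi''|\le1$. We have $\nabla_xW=\xi(\partial_xh)$. Finally, set
\[
\mu=\frac1N\sum_i\delta_{w_i},\quad\delta=\mu-g,\quad\delta U(y)=-\frac12\int\operatorname{sgn}(y-y')m'\,\delta(dw'),\quad\beta=(\sigma\partial_xh,0)-b,
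\]
and
\[
\Phi^1=[\partial_xh,\partial_xh]_g,\qquad\Phi^2=[\beta,\nabla h]_\delta-\delta U\,\partial_xh,\qquad\Psi^n_k=\frac{1}{ik}(1+q_k)\Phi^n_k\quad(n=1,2).
\]
By \eqref{qbounds}, $|\beta_k|\le C$, $|(\nabla h)_k|\le C/|k|$ and $|\Psi_k^n|\le Ck^{-2}$.

\subsection{Large Deviation Type Estimates}

Besides Bernstein's inequality, we use the following consequence of Gin\'e--Lata{\l}a--Zinn \cite[Theorem 3.3]{GLZ} and decoupling \cite{PM}.

\begin{thm}[Degenerate $U$-Statistics]\label{GLZ}
Let $x_1,\dots,x_N$ be independent. Let $\phi_{ij}(x_i,x_j)$ have mean zero in each variable, with $|\phi_{ij}|\le M_\infty$ and $N^{-2}\sum\mathbb E\phi_{ij}^2\le M_2^2$. For a universal $C_*$ and $1\le r\le N$,
\[
\mathbb P\Big(\frac1N\Big|\sum_{i\ne j}\phi_{ij}\Big|>C_*\big(M_2r+M_\infty r^{3/2}N^{-1/2}\big)\Big)\le C_*e^{-r}.
\]
\end{thm}

Call a function $Z$ of the configuration \emph{standard} if $0\le Z\le N^2$ and, for every $\mathbf w$,
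\[
\|Z\|_{L^p(\T^N)}\le Cp\qquad(1\le p\le N^{0.9}).
\]
Suppose that, for all $i,j$, the function $x_j\mapsto\Phi(z_i,z_j)$ is bounded by $\ell$ and has $L^2$ norm at most $C$. Then $|Q(\Phi)|$ is standard by Theorem \ref{GLZ}. So is $|\xi(\Phi)|^2$, by Bernstein's inequality conditionally on $x_i$ and Minkowski's inequality. In particular, $|W|$ and $|\nabla_xW|^2$ are standard.

Only finitely many standard functions occur in this section, and each is an explicit function of the configuration and of $g$. \emph{From now on, $Z$ denotes one plus their sum.}

View $h$ as a self-adjoint operator on $L^2(g\,dz)$. Its eigenvalues are at most $1-c_0$. Fix $\eta>0$ small compared with $c_0/C_*$. By \eqref{qbounds}, the operators $h$, conjugated by $\sqrt g$, form a precompact family in Hilbert--Schmidt norm as $\tau$ and $N$ vary. Cutting the spectrum at a small fixed modulus therefore gives a splitting $h=h'+h''$ into bounded pair kernels with the following properties. The Hilbert--Schmidt norm of $h''$ is at most $\eta$. The operator $h'$ has bounded rank and bounded real orthonormal eigenfunctions $\phi_\alpha$, each of mean zero in $x$.

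Let $\zeta(\mathbf w)$ be the least number such that, for all $i,j,k,\alpha,\alpha'$ and $n=1,2$,
\begin{gather}
|\Psi^2_k|+|[\partial_xh,\partial_xh]_{\delta,k}|\le\frac\zeta{k^2},\qquad|[\partial_xh,\Psi^n]_{\delta,k}|\le\frac{\zeta^n}{k^2}\qquad\text{at }(w_i,w_j),\label{z1}\\
\Big|\iint\langle\partial_xh,\Psi^2\rangle\,d(\mu^{\otimes2}-g^{\otimes2})\Big|+\Big|\iint\langle\beta,\nabla h\rangle\,d\delta^{\otimes2}\Big|\le\zeta^2,\label{z2}\\
\Big|\iint\phi_\alpha\phi_{\alpha'}\,dx\,d\delta\Big|+\Big|\iint\langle h'',h''\rangle\,d(\mu^{\otimes2}-g^{\otimes2})\Big|\le\zeta.\label{z3}
\end{gather}

\begin{lemma}\label{zetatail}
For $1\le r\le N^{0.9}$ we have $g^{\otimes N}(N\zeta^2>\ell+Cr)\le e^{-r}$.
\end{lemma}

\begin{proof}
Each quantity in \eqref{z1}, multiplied by $k^2$, has the form $\int\phi\,d\delta^{\otimes n}$. Here $n\in\{1,2\}$ is the power of $\zeta$ on the right, and $\phi$ is bounded and depends on $w_i,w_j$. Since $\mu^{\otimes2}-g^{\otimes2}=\delta\otimes\mu+g\otimes\delta$, the quantities in \eqref{z3} and the first one in \eqref{z2} are sums of averages of such integrals.

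Condition on $w_i,w_j$. Deleting the terms that contain these points or a repeated index costs $O(\|\phi\|_\infty/N)$. Bernstein's inequality and Theorem \ref{GLZ} then give
\[
N\Big|\int\phi\,d\delta^{\otimes n}\Big|^{2/n}\le Cr
\]
outside an event of probability $Ce^{-r}$.

The remaining kernel $\langle\beta,\nabla h\rangle$ is bounded by $\ell$ and by $C(1+\log_+|y-y'|^{-1})$. Its $L^2(g^{\otimes2})$ norm is thus bounded, and Theorem \ref{GLZ} applies to it as well. A union bound over the $N^{O(1)}$ quantities finishes the proof.
\end{proof}

Choose $C_1$ so large that $\{N\zeta^2>C_1\Theta\}$ and $\{Z>C_1\Theta\}$ have $g^{\otimes N}$-probability at most $e^{-5\Theta}$. Call $\mathbf w$ \emph{good} if $N\zeta^2\le C_1\Theta$. In that case $\zeta=o(1)$. Define the bad set and the corrected reference measure by
\[
\cB=\{\mathbf w\text{ not good}\}\cup\{Z>C_1\Theta\}\cup\{W>\Theta\},\qquad\Gamma=g^{\otimes N}e^{\hW}.
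\]

\begin{lemma}[Exponential Moments]\label{expmom}
There is $\varepsilon>0$ such that $\int_{\T^N}e^{(1+\varepsilon)\hW}\le C$ for every good $\mathbf w$. Moreover,
\[
\int e^{(1+\varepsilon)\hW}g^{\otimes N}\le C,\qquad\Gamma(\cB)\le e^{-c_0\Theta}.
\]
\end{lemma}

\begin{proof}
Fix a good $\mathbf w$ and let $V_\alpha=N^{-1/2}\sum_i\phi_\alpha(z_i)$. Then $Q(h')\le(1-c_0)|V|^2+C$. By \eqref{z3}, the covariance of $V$ under the uniform measure is $\mathrm{Id}+o(1)$. Bernstein's inequality along a fixed fine net of directions gives
\[
\mathbb P(|V|^2>2r)\le Ce^{-(1-\eta)r}\qquad(1\le r\le N^{0.9}).
\]
In the same range, Theorem \ref{GLZ} and \eqref{z3} give $\mathbb P(|Q(h'')|>2C_*\eta r)\le Ce^{-r}$. By the choice of $\eta$, there is $\varepsilon\in(0,1)$ with
\[
\mathbb P(W>r)\le Ce^{-(1+2\varepsilon)r}\qquad(0\le r\le2\Theta).
\]
Since $\hW\le\min(W,2\Theta)$, the first claim follows. The remaining $\mathbf w$ contribute at most $e^{4\Theta-5\Theta}$ to the second integral. Finally, $g^{\otimes N}(\cB)\le Ce^{-\Theta}$, and H\"older's inequality bounds $\Gamma(\cB)$.
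\end{proof}

\subsection{Time Evolution of the Corrected Entropy}

We kill the process at a high rate on $\cB$. Let $F\le F^N$ solve \eqref{liouville}, with the same datum and the extra term $-N^{31}1_\cB F$ on the right. Set
\[
H=\int F\log\frac F{g^{\otimes N}},\qquad\mathcal H=\int F\log\frac F\Gamma .
\]
Since $F$ has mass at most one, the entropy inequality reads
\[
\int F\phi\le H+1+\log_+\int e^\phi g^{\otimes N}.
\]
With Lemmas \ref{zetatail} and \ref{expmom}, it gives
\begin{equation}\label{Hcompare}
-1\le H\le C\mathcal H+C,\qquad\int_{\mathbf w\text{ good}}N\zeta^2F\le CH+\ell .
\end{equation}

\begin{lemma}[Evolution of the Corrected Entropy]\label{evol}
We have
\[
\frac{d\mathcal H}{dt}\le-\sigma\int F\Big|\nabla_x\log\frac F\Gamma\Big|^2+\int F\,\cR[\hW]-N^{31}\int_\cB F\log\frac F\Gamma,
\]
where
\begin{align*}
\cR[V]={}&-\int\Big(\partial_\tau\log g-\kappa\frac{\partial_y^2g}g\Big)d\mu-\sum_ia(w_i)u_i^2-(\partial_t+\mathcal A)V\\
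&+\sigma\big(\Delta_xV+|\nabla_xV|^2\big)+\frac\kappa N\Big(\sum_ia(w_i)\partial_{y_i}V+\frac14|\nabla_yV|^2\Big).
\end{align*}
\end{lemma}

\begin{proof}
The drift is divergence free, so transport and the time dependence of $\Gamma$ contribute $-\int F(\partial_t+\mathcal A)\log\Gamma$. The horizontal diffusion contributes
\[
-\sigma\int\nabla_xF\cdot\nabla_x\log\frac F\Gamma=-\sigma\int F\Big|\nabla_x\log\frac F\Gamma\Big|^2+\sigma\int F\big(\Delta_x\hW+|\nabla_x\hW|^2\big).
\]
Let $\mathbf a=(a(w_i))_i$ and $\mathbf p=\nabla_y\log F-\mathbf a$. The vertical diffusion contributes
\[
-\frac\kappa N\int F\,(\mathbf p+\mathbf a)\cdot(\mathbf p-\nabla_y\hW).
\]
Here we use $-|\mathbf p|^2+\mathbf p\cdot\nabla_y\hW\le\frac14|\nabla_y\hW|^2$ and $-\int F\,\mathbf a\cdot\mathbf p=\sum_i\int F\,(\partial_y^2g/g)(w_i)$. The killing contributes $-N^{31}\int_\cB F(1+\log(F/\Gamma))$.
\end{proof}

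\subsection{Coercivity of the Dissipation}

Fix $\mathbf w$. In this subsection, gradients and divergences of functions of the configuration are taken in $(x_1,\dots,x_N)$. For $f\ge0$ on $\T^N$ put
\[
I(f)=\int\frac{|\nabla f|^2}f,\qquad\cD(f)=\int f\,|\nabla(\log f-\hW)|^2+N^{30}\int_\cB f .
\]
We write $A\approx A'$ if
\[
A-A'=\dv\vartheta+A'',\qquad|\vartheta|+|A''|\le\ell N^{-1/2}Z .
\]
Integrating by parts and using $|\nabla\hW|^2\le Z$, we see that in this case
\begin{equation}\label{negl}
\Big|\int(A-A')f\Big|\le\frac\ell{\sqrt N}\bigg[\Big(\cD(f)\int Z^2f\Big)^{1/2}+\int Z^{3/2}f\bigg].
\end{equation}

\begin{lemma}[Product Formula]\label{product}
If $|\Phi_k|\le C$ and $|\Psi_k|\le C/|k|$, and both vanish for $|k|>N^{20}$, then
\[
\xi(\Phi)\cdot\xi(\Psi)\approx\iint\langle\Phi,\Psi\rangle\,d\mu^{\otimes2}+Q([\Phi,\Psi]_\mu).
\]
\end{lemma}

\begin{proof}
If a pair kernel satisfies $|\Xi_k|\le\ell$, then $|\partial_x^{-1}\Xi|\le\ell$, and so
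\[
N^{-1}Q(\Xi)=\dv\big(N^{-1}\xi(\partial_x^{-1}\Xi)\big)\approx0.
\]
Now expand $\xi(\Phi)\cdot\xi(\Psi)=N^{-2}\sum_i\sum_{j,l\ne i}\Phi(z_i,z_j)\cdot\Psi(z_i,z_l)$.

For the terms with $j=l$, the kernel $\Phi\cdot\Psi-\langle\Phi,\Psi\rangle$ is such a $\Xi$. These terms therefore give the first term of the formula, up to an error $\ell/N$ from the diagonal of $\mu^{\otimes2}$.

For the terms with $j\ne l$, the averages over $x_i$ sum to $Q([\Phi,\Psi]_\mu)$, apart from the missing indices $i=j$ and $i=l$. Those again have the form $N^{-1}Q(\Xi)$. What remains is $\dv\vartheta$, where $V=-\partial_x^{-1}\Phi$ and
\[
\vartheta_j=\frac1{N^2}\sum_{i\ne l;\ i,l\ne j}\Big(V(z_i,z_j)\cdot\Psi(z_i,z_l)-\int V(z_i,z_j)\cdot\Psi(z_i,z_l)\,dx_i\Big).
\]
For fixed $x_j$, each summand is bounded by $\ell$ and has mean zero in $x_i$ and in $x_l$. Theorem \ref{GLZ} and Minkowski's inequality show that $\sqrt N|\vartheta|/\ell$ is standard.
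\end{proof}

We apply this with $\xi^n=\xi(\Psi^n)$. The divergence of $\xi^n$ is $Q$ of the kernel with coefficients $(1+q_k)\Phi^n_k$. On the other hand,
\[
[\partial_xh,\Psi^n]_{g,k}=-h_k(1+q_k)\Phi^n_k=-q_k\Phi^n_k .
\]
Lemma \ref{product} therefore gives
\begin{equation}\label{stein}
Q(\Phi^n)\approx\big(\dv\xi^n+\xi^n\cdot\nabla W\big)-\iint\langle\partial_xh,\Psi^n\rangle\,d\mu^{\otimes2}-Q([\partial_xh,\Psi^n]_\delta).
\end{equation}
Since $\nabla W=\nabla\hW$ outside $\cB$, an integration by parts gives
\begin{equation}\label{stein2}
\Big|\int\big(\dv\xi^n+\xi^n\cdot\nabla W\big)f\Big|\le\Big(\cD(f)\int|\xi^n|^2f\Big)^{1/2}+N^{-20}\cD(f).
\end{equation}
By \eqref{z1} and the definition of $Z$,
\begin{equation}\label{sizes}
|\xi^1|^2\le Z,\quad|\xi^2|^2\le\zeta^2Z,\quad|Q([\partial_xh,\Psi^n]_\delta)|\le\zeta^nZ,\quad|Q([\partial_xh,\partial_xh]_\delta)|\le\zeta Z .
\end{equation}

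\begin{lemma}[Coercivity]\label{coercive}
Let $\mathbf w$ be good, and let $f$ be a probability density with $I(f)<\infty$. Then
\[
I(f)\le C(1+\cD(f)),\qquad\int Z^pf\le C\big(1+\Theta^{p-1}\cD(f)\big)\quad(1\le p\le2).
\]
Consequently, $A\approx A'$ implies $|\int(A-A')f|\le\ell N^{-1/2}+o(1)\cD(f)$.
\end{lemma}

\begin{proof}
\textbf{Step 1: The Fisher information.} The logarithmic Sobolev inequality holds on $\T^N$ with a constant independent of $N$. Combined with the entropy inequality, it gives $\int_{\cB^c}Zf\le C(1+I)$. Hence
\begin{equation}\label{rough}
\int Z^pf\le C\Theta^{p-1}(1+I)+N^{-20}\cD .
\end{equation}
So the right side of \eqref{negl} is $o(1)(1+I+\cD)$. By Lemma \ref{product},
\[
|\nabla W|^2\approx Q(\Phi^1)+Q([\partial_xh,\partial_xh]_\delta)+O(1).
\]
Using \eqref{stein}--\eqref{rough} with $n=1$, we obtain
\[
\int|\nabla W|^2f\le C+C\sqrt{\cD(1+I+\cD)}+o(1)(I+\cD).
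\]
Since $I\le2\cD+2\int|\nabla W|^2f$, the first estimate follows.

\textbf{Step 2: The moments.} We must remove the factor $\Theta^{p-1}$ from the constant term in \eqref{rough}. We use the truncation that is familiar from the tightening of defective functional inequalities. Write $f=\phi^2e^{\hW}$ with $\phi\ge0$, and let $f_R=(\phi-R)_+^2e^{\hW}$, with mass $m_R$. The gradient term of $\cD(f)$ equals $4\int|\nabla\phi|^2e^{\hW}$, so $\cD(f_R)\le\cD(f)$. By homogeneity, Step 1 gives
\[
I(f_R)\le C(m_R+\cD(f)).
\]
The function $f_R$ vanishes outside $\{\hW<-\log R\}\cup\{f>R\}$. By Markov's inequality, this set has measure at most $C/\log R$. Jensen's inequality and the logarithmic Sobolev inequality then yield
\[
m_R\log\frac{\log R}C\le CI(f_R).
\]
For a large fixed $R$ we conclude that $m_R+I(f_R)\le C\cD(f)$.

Now $f\le2R^2e^{\hW}+2f_R$. Lemma \ref{expmom} and H\"older's inequality give $\int Z^pe^{\hW}\le C$. The homogeneous form of \eqref{rough} gives $\int Z^pf_R\le C\Theta^{p-1}\cD(f)$. This proves the second estimate. Inserting it in \eqref{negl} proves the last claim, because $\ell\sqrt{\Theta/N}\to0$.
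\end{proof}

\subsection{Control of the Remainder}

The next identity is where the kinetic equation appears.

\begin{lemma}[Cancellation of the Linear Terms]\label{cancel}
For almost every $\mathbf w$, with sums over $0<|k|\le N^5$,
\[
\iint\langle\beta,\nabla h\rangle\,d\mu^{\otimes2}+\sum_k\tr(q_k\Phi^2_k)=-\sum_k\int(\partial_y+a)J_k\,d\mu+\iint\langle\beta,\nabla h\rangle\,d\delta^{\otimes2}.
\]
\end{lemma}

\begin{proof}
Since $K$ is divergence free, $\overline{b_k}\cdot(\nabla P)_k=\partial_y(\overline{v_k}P_k)$ for every pair kernel $P$. Integrating by parts gives
\begin{equation}\label{betah}
[\beta,\nabla h]_{g,k}=\gamma_kh_k^2+B_k^*h_k .
\end{equation}
We also have $h_kq_k=q_kh_k=q_k-h_k$. On the diagonal, \eqref{lyap} and \eqref{ricc} read
\begin{equation}\label{diag}
\gamma_kq_k(w,w)=-aJ_k,\qquad\re(\gamma_kh_k^2+B_k^*h_k)(w,w)=\gamma_kh_k(w,w).
\end{equation}
Substitute $\mu=g+\delta$. The terms quadratic in $\delta$ agree, so it remains to compare the constant and the linear terms.

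\textbf{The constant term.} On the right it is zero, since $\int(\partial_y+a)J_k\,g=0$. On the left it is $\sum_k\gamma_k\int h_k(w,w)g$, by \eqref{betah} and \eqref{diag}. Multiply \eqref{lyap} on the right by $1-h_k$:
\[
2\gamma_kh_k+ik[U,q_k](1-h_k)+B_k+(1+q_k)B_k^*(1-h_k)=0 .
\]
The kernels $[U,q_k]$ and $B_k+B_k^*$ vanish on the diagonal. The other terms containing $B_k^*$ have total trace $\tr\big(B_k^*(q_k-h_k-h_kq_k)\big)=0$. Also $\tr([U,q_k]h_k)=0$, because $q_k$ and $h_k$ commute. For unbounded $U$ this follows by truncating $U$, as the kernel $[U,q_k]$ is bounded by \eqref{lyap}. Hence $\int h_k(w,w)g=0$.

\textbf{The linear term.} The part of $\Phi^2$ containing $\delta U$ contributes
\[
-\sum_kik\int\delta U\,(q_k-h_k)(w,w)\,g\,dw=0,
\]
since the diagonal values are real and even in $k$. Three contributions remain, each of the form $\int(\cdot)\,d\delta$.

Placing $\delta$ in the second argument of $\langle\beta,\nabla h\rangle$ gives the integrand $\sum_k\gamma_kh_k(w,w)$. Placing it in the first argument, and adding the rest of the trace, replaces $h_k$ by $h_k+h_kq_k=q_k$. This gives the integrand
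\[
\sum_k\int\overline{\beta_k(w,w')}\cdot(\nabla q)_k(w,w')\,g(w')dw'=\sum_k\big(\gamma_k(q_k-h_k)(w,w)-\partial_yJ_k\big).
\]
By \eqref{diag}, the two integrands add up to $-\sum_k(\partial_y+a)J_k$.
\end{proof}

\begin{lemma}[Remainder Estimate]\label{remainder}
For almost every $\mathbf w$ and every probability density $f$ on $\T^N$ with $I(f)<\infty$,
\[
\int\cR[\hW]f\le\frac\sigma2\cD(f)+C\zeta^21_{\{\mathbf w\text{ good}\}}+\ell N^{-1/2}.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1: High frequencies.} A probability density on $\T$ with Fisher information $\iota$ is bounded by $1+C\sqrt\iota$, so its $H^1$ norm is at most $C(1+\iota)$. Apply this to the conditional law of $x_j$. For bounded $V$ with $\partial_{x_j}V$ bounded, we get
\[
\Big|\int fV\,\partial_{x_j}\psi(x_i-x_j)\Big|\le C\|\psi\|_{L^2(\T)}\big(\|V\|_\infty+\|\partial_{x_j}V\|_\infty\big)(1+I(f)).
\]
For every $y$, the modes $|k|>n$ of $K$ have a primitive in $x$ of $L^2$ norm at most $Cn^{-1/2}$.

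Let $\cR^\flat$ be $\cR$ with $K$ truncated at $N^5$ in the term $\sum a(w_i)u_i^2$, and at $N^{20}$ in $\mathcal A$. Since $|\nabla_i\hW|+|\partial_{x_j}\nabla_i\hW|\le CN^4$ for $j\ne i$, we obtain
\[
\Big|\int\big(\cR[\hW]-\cR^\flat[\hW]\big)f\Big|\le\frac CN(1+I(f)).
\]
The functions $\cR^\flat[\hW]$ and $\cR^\flat[W]$ agree outside $\cB$, and both are bounded by $N^{25}$. For the unbounded Couette term this uses
\[
\sum_iU(y_i)\partial_{x_i}W=\tfrac12Q\big((U(y)-U(y'))\partial_xh\big)
\]
and the bound $|k[U,h_k]|\le C$ from \eqref{ricc}.

If $\mathbf w$ is not good, then $\cD(f)\ge N^{30}$ and $I(f)\le2\cD(f)+N^2$, so the lemma follows. If $\mathbf w$ is good, Lemma \ref{coercive} allows us to replace $\cR[\hW]$ by $\cR^\flat[W]$ at a cost of $C(1+\cD(f))/N$.

\textbf{Step 2: The quadratic terms.} The term $\partial_tW=Q(\partial_\tau h)/2N$ and the last bracket in $\cR^\flat[W]$ are bounded by $\ell Z/N$. The horizontal drift of the $i$-th vortex due to the Couette flow and to $K_0$ is $(U+\delta U)(y_i)$. By \eqref{LB2},
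\[
\cR^\flat[W]\approx\sum_k\int(\partial_y+a)J_k\,d\mu+Q\big(-B+\sigma\partial_x^2h-(U+\delta U)\partial_xh\big)+\xi(\beta)\cdot\xi(\nabla h),
\]
where $B$ has coefficients $B_k$ for $0<|k|\le N^5$.

Apply Lemma \ref{product} to the last term, and use \eqref{betah}. The resulting pair kernel is $\Phi^2$ plus the kernel with coefficients
\[
-B_k-\gamma_kh_k-ikUh_k+\gamma_kh_k^2+B_k^*h_k .
\]
The Hermitian part of this expression vanishes by \eqref{ricc}. Lemma \ref{cancel} and \eqref{z2} therefore give
\[
\cR^\flat[W]\approx Q(\Phi^2)-\sum_k\tr(q_k\Phi^2_k)+O(\zeta^2).
\]

\textbf{Step 3: Conclusion.} We have $\iint\langle\partial_xh,\Psi^2\rangle\,g^{\otimes2}=-\sum_k\tr(q_k\Phi_k^2)$. So \eqref{stein}, \eqref{z2} and \eqref{sizes} yield
\[
\cR^\flat[W]\approx\dv\xi^2+\xi^2\cdot\nabla W+O(\zeta^2Z).
\]
By \eqref{stein2}, \eqref{sizes} and Lemma \ref{coercive},
\[
\int\cR^\flat[W]f\le C\zeta\sqrt{\cD(1+\cD)}+C\zeta^2(1+\cD)+o(1)\cD+\ell N^{-1/2}.
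\]
Since $\zeta=o(1)$, Young's inequality finishes the proof.
\end{proof}

\subsection{Relative Entropy Control}

\begin{proof}[Proof of Theorem \ref{main}]
Let $p(t)=\int_\cB F$. Jensen's inequality and Lemma \ref{expmom} give, after decreasing $c_0$,
\[
\int_\cB F\log\frac F\Gamma\ge p\log\frac p{\Gamma(\cB)}\ge c_0\Theta p-e^{-c_0\Theta}.
\]
Apply Lemma \ref{remainder} to the conditional density of $(x_i)_i$ given $\mathbf w$ under $F$, and insert the result in Lemma \ref{evol}. The gradient part of $\cD$ is absorbed by the horizontal dissipation, and the part $N^{30}p$ is absorbed by the killing term. With \eqref{Hcompare} we get
\[
\frac{d\mathcal H}{dt}+\frac{c_0}2\Theta N^{31}p\le\frac CN\mathcal H+\frac\ell{\sqrt N}.
\]
Also $\mathcal H(0)\le\int|W|g_0^{\otimes N}\le C$. Gr\"onwall's lemma on $[0,NT]$ and \eqref{Hcompare} yield
\[
H(t)\le\ell\sqrt N,\qquad1-\int F(t)=\int_0^tN^{31}p\le\frac{\ell\sqrt N}\Theta=\ell N^{-1/4}.
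\]

Let $\widetilde F$ be the symmetrization of $F/\int F$. Since $F\le F^N$ and $F^N$ is symmetric, $\|F^N-\widetilde F\|_{L^1}\le\ell N^{-1/4}$. By convexity, the relative entropy of $\widetilde F$ with respect to $g^{\otimes N}$ is at most $\ell\sqrt N$. That of its $n$-particle marginal is then at most $2n\ell/\sqrt N$, and the Csisz\'ar--Kullback--Pinsker inequality gives the claimed bound. The bound passes to the weak limit $M\to\infty$.
\end{proof}

\section{Regularity Estimates}\label{sec3}

\subsection{The Lyapunov and Riccati Equations}

\begin{proof}[Proof of Proposition \ref{corrector}]
We take $k\ge1$ and define the negative modes by conjugation. Let $\cL=\gamma_k+ikU+B_k$ on $L^2(g)$. This operator governs the $k$-th mode of the linearized mean-field equation. We have $|B_k|\le C$, and the derivatives of $B_k$ in $y$ and $y'$ are bounded by $Ck$.

\textbf{Step 1: Decay of the semigroup.} We claim that
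\begin{equation}\label{decay}
\|e^{-t\cL}\|\le Ce^{-c_0k^2t}.
\end{equation}
For large $k$ this follows from $\re\cL\ge\gamma_k-C$. For fixed $k$, the operator $B_k$ is compact, so $e^{-t\cL}$ has essential spectral radius at most $e^{-\gamma_kt}$. It is thus enough to exclude eigenvalues with nonpositive real part.

Write such an eigenvalue as $\gamma_k+ikc$, so that $\im c\ge\sigma k$. For an eigenfunction $f$, set $\psi=G_k*\int mfg\,d\lambda$. Then $(U-c)f=a\psi$. Hence $\psi\ne0$, and $\psi$ lies in the kernel of \eqref{rayleigh}. This contradicts stability. The bound is uniform in $\tau$, because $\cL(\tau)-\cL(\tau')\to0$ in norm as $\tau'\to\tau$ and $[0,T]$ is compact.

\textbf{Step 2: The kernels.} Define the Hilbert--Schmidt operator
\[
q_k=-\int_0^\infty e^{-t\cL}(B_k+B_k^*)e^{-t\cL^*}dt,\qquad\text{so that}\quad1+q_k=2\gamma_k\int_0^\infty e^{-t\cL}e^{-t\cL^*}dt .
\]
It solves \eqref{lyap} and has norm at most $Ck^{-2}$. Since $\|e^{-t\cL^*}f\|\ge e^{-(\gamma_k+C)t}\|f\|$, we have $1+q_k\ge c_0$. Equation \eqref{lyap} can be written in two ways:
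\begin{gather*}
q_k(\cdot,w')=-\big(\cL+\gamma_k-ikU(y')\big)^{-1}\big[B_k(\cdot,w')+(1+q_k)B_k^*(\cdot,w')\big],\\
q_k(w,w')=-\frac{(B_k+B_k^*+B_kq_k+q_kB_k^*)(w,w')}{2\gamma_k+ik(U(y)-U(y'))}.
\end{gather*}
By \eqref{decay}, the resolvent in the first formula has norm at most $Ck^{-2}$. Thus $w'\mapsto q_k(\cdot,w')$ is continuous with values in $L^2(g)$, of norm at most $Ck^{-2}$, and $Ck^{-1}$-Lipschitz in $y'$. The numerator in the second formula is then bounded by $C$ and is $Ck$-Lipschitz in $y$ and $y'$. This gives \eqref{qbounds} for $q_k$. The derivative $\partial_\tau q_k$ solves the same equation with $B_k+B_k^*$ replaced by another bounded kernel, so $|\partial_\tau q_k|\le Ck^{-2}$.

Set $h_k=1-(1+q_k)^{-1}=q_k-q_k(1+q_k)^{-1}q_k$. The last expression shows that $h_k$ inherits these bounds. Multiplying \eqref{lyap} on both sides by $1-h_k$ gives \eqref{ricc}.

\textbf{Step 3: The flux.} For $c=r+i\sigma k$, let $R_c=(\cL-ikr)^{-1}$ and $T_c=v_kR_c$. Solving $ik(U-c)f+B_kf=\phi$ for the stream function, as in Step 1, gives
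\[
T_c(w,w')=-\frac{G_k^c(y,y')\,m'}{U(y')-c},\qquad R_c=\frac{1-aT_c}{ik(U-c)} .
\]
The Green function is bounded uniformly in $r$; see \eqref{Gbound} below. By Plancherel's theorem,
\[
1+q_k=\frac{k\gamma_k}\pi\int R_cR_c^*\,dr.
\]
Since $\re v_k(w,w)=0$, it follows that
\[
J_k=\frac{k\gamma_k}\pi\int\re\,(R_cT_c^*)(w,w)\,dr .
\]
Green's identity for \eqref{rayleigh} gives
\[
\im G_k^c(y,y)=\sigma k\int\frac{|G_k^c(y,y')|^2\,\omega'(y')}{|U(y')-c|^2}\,dy'.
\]
Substituting the formulas for $R_c$ and $T_c$, we find
\[
\re\,(R_cT_c^*)(w,w)=\frac\sigma{|U(y)-c|^2}\int\frac{|G_k^c(y,y')|^2}{|U(y')-c|^2}\big(m\,\omega'(y')-a(w)E(y')\big)dy'.
\]
Integrating in $r$ and summing over $\pm k$ gives \eqref{flux}, with the kernel \eqref{kernel}.
\end{proof}

\subsection{Solutions of the Kinetic Equation}

\begin{proof}[Proof of Proposition \ref{exist}]
\textbf{Step 1: The coefficients.} Let $u=U-sy\in W^{1,\infty}$, so that $\omega=-u'$. Equip $H^1(\R)$ with the norm $\|\phi\|_k^2=\|\phi'\|_2^2+k^2\|\phi\|_2^2$. For $\im c\ge\sigma k$, the potential in \eqref{rayleigh} defines the form
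\[
\int\frac{\omega'\phi\psi}{U-c}=-\int\omega\Big(\frac{\phi\psi}{U-c}\Big)'.
\]
This form has norm at most $Ck^{-2}$ and depends smoothly on $u\in W^{1,\infty}$. As $\omega\in L^1\cap L^\infty$, it is compact and tends to zero as $|c|\to\infty$.

By the Fredholm alternative, stability is therefore equivalent to a uniform bound on the inverses of \eqref{rayleigh} from $H^{-1}$ to $H^1$, in these norms. In particular it is an open condition, and it implies
\begin{equation}\label{Gbound}
\|G_k^c(y,\cdot)\|_k\le Ck^{-1/2}.
\end{equation}
The $k$-th term of $\cK f$ is then bounded by $Ck^{-3}\|f\|_\infty$. After an integration by parts in $y'$, the $k$-th term of $\cK f'$ is bounded by $Ck^{-2}\|f\|_\infty$. The same bounds hold for all derivatives with respect to $u$.

Hence $D=\cK E\ge0$ and $A=\cK\omega'$ are smooth $L^\infty$-valued functions of $(u,E)\in W^{1,\infty}\times L^\infty$. These maps commute with translations in $y$. The chain rule therefore gives
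\begin{equation}\label{tame}
\|D\|_{W^{n,\infty}}+\|A\|_{W^{n,\infty}}\le C_n\big(1+\sup_m\|g\|_{W^{n,\infty}}\big)\qquad(n\ge1),
\end{equation}
where $C_n$ depends only on lower norms of $g$ and on the bound for the inverses.

\textbf{Step 2: The fixed point.} For Lipschitz $D\ge0$, the propagator $S$ of $\partial_y(\kappa+D)\partial_y$ is a contraction on $L^1$ and $L^\infty$. On both spaces it satisfies $\|S(\tau,\tau')\partial_y\|\le C(\tau-\tau')^{-1/2}$; see \cite{LSU} for the linear parabolic theory.

Given $g$, solve
\[
\partial_\tau\tilde g=\partial_y\big((\kappa+D)\partial_y\tilde g-mA\tilde g\big),\qquad\tilde g(0)=g_0 .
\]
Consider the nonnegative $g$ that lie in a fixed ball of $W^{1,1}\cap W^{1,\infty}$ and are close to $g_0$ in $L^1\cap L^\infty$, uniformly in $m$. Duhamel's formula for $\tilde g$ and $\partial_y\tilde g$ shows that, for small $T$, the map $g\mapsto\tilde g$ preserves this set. It also shows that the map contracts the $L^1\cap L^\infty$ distance by a factor $C\sqrt T$. This gives a solution. It can be continued as long as its $W^{1,\infty}$ norm and the inverses of \eqref{rayleigh} stay bounded.

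Higher derivatives are bounded inductively by Duhamel's formula, since \eqref{tame} is linear in the top norm. Finally, $g/g_0$ solves a uniformly parabolic equation with bounded coefficients, smooth in $y$, and with datum $1$. It is therefore bounded above and below and has bounded derivatives. So $g$ is regular.
\end{proof}

\section{Vanishing Viscosity Estimates}\label{sec4}

In this section $s=1$, and all constants are independent of $\sigma$. In the first two subsections we assume $\|\omega\|_{C^{3/2}}\le2\varepsilon_0$, so that $\frac12\le U'\le2$.

\subsection{The Dressed Green Function}

\begin{lemma}\label{dressed}
If $\varepsilon_0$ is small, the profile is stable for every $\sigma>0$, and
\[
|G_k^c(y,y')|\le Ck^{-1}e^{-k|y-y'|/2}.
\]
Moreover, the function $S_k=k\big(|G_k^c(y,y')|^2-G_k(y-y')^2\big)$ has $C^{1/2}$ norm at most $Ck^{-3/2}$ in $(y,y',c)$, on $\{\im c>0\}$.
\end{lemma}

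\begin{proof}
Let $|\phi|_k=\|\phi\|_\infty+k^{-1/2}[\phi]_{C^{1/2}}$. By the Plemelj--Privalov theorem \cite{Mu}, the Cauchy integral maps $C^{1/2}\cap L^1$ into $C^{1/2}$ of the upper half-plane. Changing variables by $U$ and rescaling, we get
\begin{equation}\label{privalov}
\Big|c\mapsto\int\frac{\phi(r)}{U(r)-c}\,dr\Big|_k\le C\big(|\phi|_k+k\|\phi\|_1\big).
\end{equation}
Put $\mathcal T\phi=G_k*\big(\omega'\phi/(U-c)\big)$. Let $e(y)$ be either $1$ or $e^{k|y-y'|/2}$, and set $\Pi_y(r)=e(y)G_k(y-r)/e(r)$. In the norm on the right of \eqref{privalov}, $\Pi_y$ is bounded by $Ck^{-1}$, and $\Pi_y-\Pi_{\tilde y}$ is bounded by $Ck^{-1}(k|y-\tilde y|)^{1/2}$. Hence
\[
|e\,\mathcal T\phi|_k\le C\varepsilon_0k^{-1}|e\,\phi|_k .
\]
With $e=1$ this proves stability. With the exponential weight, the Neumann series for $G_k^c(\cdot,y')=(1-\mathcal T)^{-1}G_k(\cdot-y')$ gives
\[
\big|e\,\big(G_k^c(\cdot,y')-G_k(\cdot-y')\big)\big|_k\le Ck^{-2}.
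\]
The same holds in the variable $y'$, by symmetry.

For the dependence on $c$, we use the resolvent identity
\[
G_k^c(y,y')-G_k^{\tilde c}(y,y')=\int G_k^c(y,r)\,\omega'(r)\,G_k^{\tilde c}(r,y')\Big(\frac1{U(r)-c}-\frac1{U(r)-\tilde c}\Big)dr .
\]
By \eqref{privalov}, this is bounded by $Ck^{-2}(k|c-\tilde c|)^{1/2}$. Together with $|G_k|_k\le C/k$, these bounds prove the claim on $S_k$.
\end{proof}

\subsection{The Coulomb Logarithm}

Define
\[
\mathsf m(r)=\sum_{k\ge1}\frac\pi{2k}e^{-2k|r|}P_{2\sigma k}(r)=\sum_{k\ge1}\frac{\sigma e^{-2k|r|}}{r^2+4\sigma^2k^2},\qquad\cM f=\frac1\Lambda\,\mathsf m*f .
\]
The integral of $e^{-2k|r|}P_{2\sigma k}(r)$ equals $1+O(k\sqrt\sigma)$ if $\sigma k^2\le1$, and is $O(1/(\sigma k^2))$ otherwise. Comparing sums with integrals, we find
\begin{equation}\label{mprop}
\int\mathsf m=\Lambda+O(1),\qquad|r|\,\mathsf m(r)+r^2|\mathsf m'(r)|\le C,\qquad\int_{|r|>1}\mathsf m\le C .
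\end{equation}

Let $(\Delta_j)_{j\ge0}$ be the inhomogeneous Littlewood--Paley projectors. Let $0\le\varphi\le1$ be a smooth cutoff equal to $1$ near $0$, and set $p_j=\Lambda^{-1}\int\mathsf m(r)\varphi(2^jr)\,dr$. Then
\begin{equation}\label{LP}
\begin{gathered}
0\le p_j\le1+C/\Lambda,\qquad|p_0-1|+|p_{j+1}-p_j|\le C/\Lambda,\\
\|(\cM-p_j)\Delta_jf\|_\infty\le C\Lambda^{-1}\|\Delta_jf\|_\infty .
\end{gathered}
\end{equation}
The first line is immediate from \eqref{mprop}. For the second, split $\mathsf m$ using $\varphi(2^j\cdot)$. The inner part has first absolute moment $O(2^{-j})$. The derivative of the outer part has $L^1$ norm $O(2^j)$, and for $j=0$ the outer part itself has bounded mass. The Bernstein inequalities for $\Delta_jf$ then give the bound.

In particular, $\cM$ is bounded on $C^{1/2}$, and
\begin{equation}\label{Mid}
\|\cM f-f\|_{C^{1/2}}\le C\Lambda^{-1}\|f\|_{W^{1,\infty}} .
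\end{equation}

\begin{lemma}\label{coulomb}
We have $\|\Lambda^{-1}\cK f-(\cM f)/U'\|_{C^{1/2}}\le C\Lambda^{-1}\|f\|_{C^{1/2}}$.
\end{lemma}

\begin{proof}
In the formula for $\cK f$, use the arguments of the two Poisson kernels as integration variables. Then $y'$ and $c$ are uniformly Lipschitz functions of $y$. By Lemma \ref{dressed}, replacing $|G_k^c|^2$ by $G_k^2$ changes $\cK$ by an operator of norm at most $C\sum_kk^{-3/2}$ on $C^{1/2}$. Since $P_\varepsilon*P_\varepsilon=P_{2\varepsilon}$, what remains is
\[
\sum_{k\ge1}\frac\pi{2k}\int e^{-2k|y'-y|}P_{2\sigma k}(r)\frac{f(y')}{U'(y')}\,dr,\qquad y'=U^{-1}(U(y)+r).
\]
The difference $e^{-2k|y'-y|}-e^{-2k|r|}$ and its derivative in $y$ are bounded by $Ck|r|e^{-k|r|}$. The integral of this bound against $P_{2\sigma k}$ is at most $C\min(k\sqrt\sigma,1/(\sigma k^2))$, which is summable against $1/k$ uniformly in $\sigma$. So, up to another bounded operator,
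\[
\cK f=\Lambda\,\Big(\cM\big[(f/U')\circ U^{-1}\big]\Big)\circ U .
\]

It remains to commute $\cM$ with composition by $U$ and with multiplication by $1/U'$. Each of these operators $\mathcal P$ is bounded on $C^{1/4}$ and on $C^{3/4}$. Therefore
\[
\|\Delta_j\mathcal P\Delta_lf\|_\infty\le C2^{-j/2}2^{-|j-l|/4}\|f\|_{C^{1/2}} .
\]
By \eqref{LP},
\[
\Delta_j[\cM,\mathcal P]f=\sum_l(p_j-p_l)\Delta_j\mathcal P\Delta_lf+O\big(\Lambda^{-1}2^{-j/2}\|f\|_{C^{1/2}}\big).
\]
Since $|p_j-p_l|\le C|j-l|/\Lambda$, the commutator has norm $O(1/\Lambda)$ on $C^{1/2}$.
\end{proof}

\subsection{Convergence to the Local Equation}

We use the Schauder estimates for forcing that is only bounded in time \cite{KP}. Suppose that $\partial_\theta\phi=\partial_y(d\,\partial_y\phi+\mathsf F)$ and $\phi(0)=0$, where $d\ge\nu/2$ is smooth and bounded with bounded derivatives. Then, for $\theta\le T$,
\begin{equation}\label{schauder}
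\|\phi(\theta)\|_{C^{3/2}}\le C\sup_{[0,\theta]}\|\mathsf F\|_{C^{1/2}},\qquad
\|\phi(\theta)\|_{C^{5/4}}\le C\int_0^\theta\frac{\|\mathsf F(\theta')\|_{C^{1/2}}}{(\theta-\theta')^{7/8}}\,d\theta'.
\end{equation}
The first bound is the $C^{5/2}$ estimate for a primitive of $\phi$. The second follows from Duhamel's formula for that primitive.

\begin{proof}[Proof of Theorem \ref{inviscid}]
\textbf{Step 1: The limit equation.} Let $\bar\omega=e^{\nu\theta\partial_y^2}\omega_0$ and $S=1-\bar\omega$. Then $\|\bar\omega\|_{C^{3/2}}\le\varepsilon_0$. With $\bar\omega$ prescribed, \eqref{dubin} is solved locally in time by the fixed point argument of Section \ref{sec3}. The difference $\int m\bar g\,d\lambda-\bar\omega$ solves a linear diffusion equation with zero datum, so it vanishes.

Each $\bar g(m,\cdot)$ solves a divergence-form equation with diffusivity at least $\nu$ and bounded drift. Nash's estimate bounds $\bar g$, and hence the diffusivity, on finite time intervals. The De Giorgi--Nash and Schauder estimates \cite{LSU} then bound all derivatives. So $\bar g=\bar g^\nu$ is global and regular.

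\textbf{Step 2: The error equation.} Let $g^\sigma$ be the maximal solution from Proposition \ref{exist}. Set
\[
r(\theta)=g^\sigma(\theta/\Lambda)-\bar g(\theta),\qquad\eta=\int mr\,d\lambda,\qquad Y(\theta)=\sup_{[0,\theta]}\sup_m\|r\|_{C^{5/4}} .
\]
We work on the largest subinterval of $[0,T]$ starting at $0$ on which $\sup_m\|r\|_{C^{3/2}}\le1$ and $\|\eta\|_{C^{3/2}}\le\varepsilon_0$. There Lemmas \ref{dressed} and \ref{coulomb} apply to $g^\sigma$. With \eqref{Mid} they give
\begin{equation}\label{req}
\partial_\theta r=\partial_y\Big[\Big(\nu+\frac{\bar E}S\Big)\partial_yr-\frac{m\bar g}S\,\cM\partial_y\eta+\mathsf F\Big],\qquad\|\mathsf F\|_{C^{1/2}}\le C(\Lambda^{-1}+Y).
\end{equation}

The term containing $\cM$ is of top order and is not small, so we estimate $\eta$ first. Multiply \eqref{req} by $m$, integrate against $\lambda$, and apply $\Delta_j$. By \eqref{LP},
\[
\partial_\theta\Delta_j\eta=\partial_y\Big[\Big(\nu+(1-p_j)\frac{\bar E}S\Big)\partial_y\Delta_j\eta+\mathsf F_j\Big],\qquad\|\mathsf F_j\|_{C^{1/2}}\le C(\Lambda^{-1}+Y).
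\]
Here we used that $[\Delta_j,\bar E/S]$ is bounded from $L^\infty$ to $W^{1,\infty}$, uniformly in $j$. For small $\sigma$ the diffusivity is at least $\nu/2$. Applying \eqref{schauder} and taking the supremum over $j$ gives $\|\eta\|_{C^{3/2}}\le C(\Lambda^{-1}+Y)$.

We may now treat $\cM\partial_y\eta$ in \eqref{req} as a forcing term. Then \eqref{schauder} gives
\[
\|r(\theta)\|_{C^{3/2}}\le C(\Lambda^{-1}+Y(\theta)),\qquad Y(\theta)\le C\int_0^\theta\frac{\Lambda^{-1}+Y(\theta')}{(\theta-\theta')^{7/8}}\,d\theta'.
\]
The singular Gr\"onwall lemma yields $\|r\|_{C^{3/2}}\le C/\Lambda$. For small $\sigma$ this improves both bounds that define our interval. By Lemma \ref{dressed} and the resolvent identity, the inverses of \eqref{rayleigh} stay bounded there for fixed $\sigma$. So the solution continues up to $\theta=T$, which proves (1). Since both functions are probability densities, the convergence also holds in $C([0,T];L^1)$.

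\textbf{Step 3: The limit $\nu\to0$.} Assume that $\lambda$ has finite support and $\nu\le1$. Put $\phi=\bar g^\nu/g_0$, $d=\nu+\bar E/S$, $\alpha=\partial_y\bar\omega/S$ and $a_0=\partial_y\log g_0$. With primes denoting $y$-derivatives,
\[
\partial_\theta\phi=(d\phi')'+d\Big(2a_0\phi'+\frac{g_0''}{g_0}\phi\Big)+d'a_0\phi-m\alpha\phi'-m(\alpha'+\alpha a_0)\phi .
\]
The functions $\alpha$ and $1/S$ have bounded derivatives, uniformly in $\nu$. As long as $\phi\ge1/2$, we have $E_0\le Cd$, and therefore
\[
|\partial_y^nd|\le C_n\,d\sum_{j\le n}\sum_m|\partial_y^j\phi|\qquad(n\ge1).
\]

Differentiate the equation three times, test against $e^{-\langle y-y_0\rangle}\partial_y^3\phi$, and sum over $m$. The transport term $m\alpha\phi'$ is handled by an integration by parts. Every other term with four derivatives carries a factor $d$, and is absorbed by the dissipation $\int e^{-\langle y-y_0\rangle}d\,|\partial_y^4\phi|^2$. The lower derivatives are treated in the same way.

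This bounds $\phi$ in the uniformly local space $H^3$, and keeps it in $[1/2,2]$, on an interval $[0,T_0]$ independent of $\nu$. The same estimate without derivatives, applied to the difference of two solutions, shows that the family $\phi$ is Cauchy in the uniformly local space $L^2$ as $\nu\to0$. By interpolation it converges in $C^2$. Multiplying by $g_0$ proves (2).
\end{proof}

\end{document}
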